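\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1.15in]{geometry}

\DeclareMathOperator{\Cay}{Cay}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{A geodetic group that is not virtually free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\parskip\medskipamount

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Corollary}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Remark}[Thm]{Remark}
\newtheorem*{thm}{Theorem}
\newtheorem*{question}{Question}

\begin{document}

\begin{abstract}
We construct a finitely generated group that is not virtually free, but has a Cayley graph in which any two vertices are joined by a unique shortest path.
This gives a negative answer to a question of Shapiro from 1997.
The Cayley graph has every finite graph as a minor, and the construction yields continuum many such groups, none of them finitely presented.
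For the proof, we make half of the vertices of the trivalent tree into the non-zero elements of a vector space in which every ball is a subspace, and we determine the geodesics of an associated lamplighter graph.
\end{abstract}

\maketitle

\section{Introduction}

A connected graph is \emph{geodetic} if any two of its vertices are joined by exactly one shortest path.
A finitely generated group is \emph{geodetic} if its Cayley graph with respect to some finite generating set is geodetic.

Many properties of trees, when imposed on Cayley graphs, single out the virtually free groups or a class close to them.
The exclusion of minors is a good example.
Ostrovskii and Rosenthal \cite{OR} showed that every locally finite Cayley graph of a virtually free group excludes some finite graph as a minor, and Khukhro \cite{Khu} proved that no other finitely generated groups have this property.
The groups with at least one minor-excluded Cayley graph are now also understood, even up to quasi-isometry \cite{EGL,Mac}.

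Uniqueness of geodesics is the most basic metric property of trees, and it has been much harder to handle.
The problem of describing the geodetic graphs goes back to Ore \cite{Ore}.
Free groups are geodetic, and so are finite groups, since complete graphs are geodetic.
It follows that the \emph{plain} groups, that is, the free products of finitely many finite groups and a free group of finite rank, are geodetic.
All of these groups are virtually free, and Shapiro asked whether there are any other examples.

\begin{question}[\cite{Sha}, p.~286]
Is every geodetic group plain?
\end{question}

The work on this question and its variants includes the following.
\begin{itemize}
\item
Papasoglu \cite{Pap} proved that hyperbolic geodetic groups are virtually free.
Elder, Piggott and Townsend \cite{EPT} extended this to Cayley graphs with a bounded number of geodesics between any two vertices.
\item
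Elder and Piggott \cite{EP} proved that a group is plain if it has a geodetic Cayley graph whose isometrically embedded cycles have length at most $5$.
\item
Abraham, Elder, Piggott and Townsend \cite{AEPT} obtained new geodetic Cayley graphs of free products by subdividing edges.
\item
Carvalho \cite{Car} found a virtually free group that is not plain, and has a Cayley graph with at most two geodesics between any two vertices.
\end{itemize}

The preprint \cite{EGPST}, in its version of April 2024, asserts that every locally finite, quasi-transitive, geodetic graph is quasi-isometric to a tree.
The more recent paper \cite{Car} lists it as unknown whether geodetic groups are hyperbolic.
Our examples contradict the assertion of \cite{EGPST}, and in Remark~\ref{gap} we identify a step of its proof that fails for them.

We show that the answer to Shapiro's question is negative, and that uniqueness of geodesics does not force a group to be virtually free, hyperbolic, or even finitely presented.

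\begin{thm}
There is a finitely generated group that has a geodetic Cayley graph and is not virtually free.
The Cayley graph is $7$-regular and has every finite graph as a minor.
The group contains an infinite elementary abelian $2$-group and is not finitely presented.
\end{thm}

The construction gives continuum many geodetic groups, so some of them have unsolvable word problem (Corollary~\ref{many}).
It also gives a geodetic graph that is $2$-connected, one-ended and quasi-transitive, with all degrees equal to $3$ or $4$ (Corollary~\ref{graph}).

This graph is a quotient of a lamplighter graph over the trivalent tree.
Lamplighter graphs are far from geodetic, because lamps can be switched in different orders.
We remove the ambiguity by imposing relations under which switching any two distinct lamps is the same as switching a single third lamp.
The resulting graph consists of infinitely many trees, any two of which are joined by exactly one edge.
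This pattern resembles the metric tree arrangements that describe tropical planes \cite{HJJS}, although we use nothing from that theory.
Its smallest instance is $K_4$ with every edge subdivided into three, which is a classical geodetic graph (see \cite{Ple}).

Section~\ref{FreeSection} explains how to pass from a geodetic graph with a group action to a geodetic Cayley graph.
The relations between the lamps are constructed in Section~\ref{SpaceSection}, and the theorem is proved in Section~\ref{ResultSection}.

\section{Geodetic graphs and free products}\label{FreeSection}

All graphs are simple and undirected, and generating sets are finite and closed under inverses.
A graph is \emph{quasi-transitive} if its automorphism group has finitely many orbits of vertices.
A finite graph $\Delta$ is a \emph{minor} of $\Gamma$ if $\Gamma$ has disjoint connected subgraphs, one for each vertex of $\Delta$, such that the subgraphs corresponding to adjacent vertices of $\Delta$ are joined by an edge.

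Gluing geodetic graphs along single vertices, in the pattern of a tree, produces a geodetic graph.
This standard fact is the reason why plain groups are geodetic, and related constructions appear in \cite{AEPT}.
We need it in the following form.

\begin{Lemma}\label{Glue}
Let $\Gamma$ be a locally finite geodetic graph.
Suppose that a group $G$ acts on $\Gamma$, freely on the vertices and with exactly two orbits of vertices, represented by $o$ and $o'$.
Then $G*\Z$ has a geodetic Cayley graph of degree $\deg(o)+\deg(o')$ that contains $\Gamma$ as a subgraph.
\end{Lemma}

\begin{proof}
Write $H=G*\langle z\rangle$, with $z$ of infinite order.
Identify the vertex set of $\Gamma$ with $G\sqcup Gz\subset H$ by sending $go$ to $g$ and $go'$ to $gz$.
Let $\Lambda$ be the graph with vertex set $H$ that is the union of the translates $h\Gamma$, for $h\in H$.
The translate $h\Gamma$ depends only on the coset $hG$.
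Each $h\in H$ lies in exactly two translates, namely those indexed by $hG$ and $hz^{-1}G$.

The incidence graph between the translates and the elements of $H$ is thus the barycentric subdivision of the Bass--Serre tree of $H$, viewed as the HNN extension of $G$ over the trivial subgroup \cite{Ser}.
In particular, it is a tree, and so $\Lambda$ is connected.
Given $x,y\in H$, let $x=x_0,x_1,\ldots,x_n=y$ be the elements of $H$ on the path from $x$ to $y$ in this tree.
A path from $x$ to $y$ in $\Lambda$ without repeated vertices visits $x_0,\ldots,x_n$ in order, and between $x_{i-1}$ and $x_i$ it stays in the unique translate containing both.
Since each translate is geodetic, so is $\Lambda$.

Finally, $\Lambda$ is connected and invariant under left multiplication.
Hence $\Lambda=\Cay(H,S)$, where $S$ is the set of the $\deg(o)+\deg(o')$ neighbours of the identity.
\end{proof}

\section{A vector space on a tree}\label{SpaceSection}

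Let $T$ be the trivalent tree, with path metric $d$, and write $[p,q]$ for the segment between vertices $p$ and $q$.
The \emph{branches} at a vertex $c$ are the three components of $T-c$.
The \emph{median} of three vertices is the unique vertex lying on all three segments between them.

We regard $T$ as the universal cover of the graph consisting of two vertices joined by three edges.
The deck group $F$ is free of rank two.
It acts freely on the vertices of $T$, and its two orbits are the two sides of the bipartition of $T$.
We call the vertices in one orbit \emph{even}, and those in the other \emph{odd}.
The distance between two even vertices is even, so the segment between them has a vertex as its midpoint.

Let $X$ be the set of even vertices together with a new element $0$, which is fixed by $F$.
For a vertex $c$ and an integer $r\geq -1$, define the \emph{ball}
\[
X(c,r)=\{0\}\cup\{u : u \text{ is an even vertex and } d(c,u)\leq r\}.
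\]
Call the pair $(c,r)$ \emph{exact} if $c$ and $r$ are both even or both odd.
If $r\geq 0$ and $(c,r)$ is not exact, then $X(c,r)=X(c,r-1)$, so every ball comes from an exact pair.

Suppose that $(c,r)$ is exact and $r\geq 1$, and let $c_1,c_2,c_3$ be the neighbours of $c$.
Let $S_i$ be the set of vertices at distance $r$ from $c$ in the branch containing $c_i$.
The pairs $(c,r-2)$ and $(c_i,r-1)$ are exact, and
\begin{equation}\label{split}
X(c,r)=X(c,r-2)\sqcup S_1\sqcup S_2\sqcup S_3,
\qquad
X(c_i,r-1)=X(c,r-2)\sqcup S_i .
\end{equation}
Since $|S_i|=2^{r-1}$, induction gives
\begin{equation}\label{size}
|X(c,r)|=2^{r+1}\quad\text{for every exact pair } (c,r).
\end{equation}
Thus $X(c,r)$ is the union of three subsets of half its size, which pairwise meet in one subset of a quarter of its size.
This is how a vector space over $\F_2$ is covered by the three hyperplanes containing a subspace of codimension two.
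We now show that the analogy can be realised for all balls at once.

\begin{Prop}\label{Space}
There is an addition that makes $X$ a vector space over $\F_2$, with zero element $0$, such that $F$ acts linearly and every ball is a subspace.
\end{Prop}

\begin{proof}
By induction on $r$, we make $X(c,r)$ a vector space for every exact pair $(c,r)$, in such a way that
\begin{enumerate}
\item[(a)] if $r\geq 1$, the inclusion $X(c_i,r-1)\to X(c,r)$ is linear for each neighbour $c_i$ of $c$;
\item[(b)] each $g\in F$ restricts to a linear isomorphism $X(c,r)\to X(gc,r)$.
\end{enumerate}
For $r\leq 0$ the balls have at most two elements, and there is nothing to choose.

Let $r\geq 1$, fix one vertex $c$ such that $(c,r)$ is exact, and put $Y=X(c,r-2)$.
Then $Y$ is a subspace of each $X(c_i,r-1)$: this is trivial for $r=1$, and follows from (a) for $r\geq 2$.
By \eqref{split} and \eqref{size}, it has index two and its other coset is $S_i$.
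Choose any $x_i\in S_i$ for $i=1,2,3$, and let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the non-zero elements of $\F_2^2$.
Define
\[
Y\oplus \F_2^2\to X(c,r),\qquad (y,0)\mapsto y,\qquad (y,\varepsilon_i)\mapsto y+x_i,
\]
where $y+x_i$ is computed in $X(c_i,r-1)$.
This map is a bijection by \eqref{split}, and we use it to define the addition on $X(c,r)$.
Property (a) holds at $c$ by construction.

Every other exact pair of radius $r$ is $(gc,r)$ for a unique $g\in F$, and we use $g$ to transport the addition to $X(gc,r)$.
Then (b) holds, and (a) holds at $gc$ because (b) holds for radius $r-1$.
This completes the induction.

We claim that the sum of $u,v\in X$ does not depend on the exact pair $(c,r)$ with $u,v\in X(c,r)$ that is used to compute it.
This is clear if $u=v$ or if one of them is $0$.
Otherwise $r\geq 1$, and \eqref{split} leaves two possibilities.
Either $u$ and $v$ both lie in some $X(c_i,r-1)$, or they lie in different sets $S_i$, in which case $c$ is the midpoint of $[u,v]$ and $r=d(u,v)/2$.
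By (a) and induction on $r$, the sum therefore always agrees with the one computed in the ball of radius $d(u,v)/2$ about this midpoint.

We have thus defined an addition on $X$.
Any three elements lie in a common ball, so the vector space axioms hold.
The balls are subspaces, and $F$ acts linearly by (b).
\end{proof}

\begin{Remark}\label{choice}
In the construction, $x_1+x_2=x_3$.
Once $x_1$ and $x_2$ are fixed, there are $2^{r-1}$ choices for $x_3$.
So at every stage $r\geq 2$, whatever the earlier choices were, there are at least two ways to continue.
They give different values to the sum of some two even vertices at distance $2r$.
\end{Remark}

Fix an addition produced by this construction.
We record the two facts about it that we will use.

\begin{Lemma}\label{Third}
Let $u_1,\ldots,u_k$, with $k\geq 2$, be distinct even vertices that lie in this order on a segment.
Let $c$ be the midpoint of $[u_1,u_k]$, and let $r=d(c,u_1)$.
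Then $u_1+\cdots+u_k$ is an even vertex at distance $r$ from $c$, in the branch at $c$ that contains neither $u_1$ nor $u_k$.
\end{Lemma}

\begin{proof}
The pair $(c,r)$ is exact.
Number the branches so that $u_1\in S_1$ and $u_k\in S_2$.
The quotient $X(c,r)/X(c,r-2)$ has order four, and its non-zero elements are the cosets $S_1,S_2,S_3$.
The vertices $u_2,\ldots,u_{k-1}$ lie in $X(c,r-2)$, so the sum lies in $S_1+S_2=S_3$.
\end{proof}

In particular, if $u$ and $v$ are distinct even vertices, then $u$, $v$ and $u+v$ are pairwise at the same distance.

\begin{Lemma}\label{Basis}
The even vertices on a segment are linearly independent.
If the segment has even endpoints, length $2r$ and midpoint $c$, then they form a basis of $X(c,r)$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{Third}, no non-empty set of even vertices on a segment has sum $0$.
In the second statement the segment has $r+1$ even vertices, and $X(c,r)$ has dimension $r+1$ by \eqref{size}.
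\end{proof}

\section{Constructing geodetic groups}\label{ResultSection}

Define a graph $\Gamma$ whose vertices are the pairs $(A,p)$, where $A\in X$ and $p$ is a vertex of $T$.
Its edges are of two kinds.
\begin{itemize}
\item
\emph{Tree edges} join $(A,p)$ to $(A,q)$ whenever $p$ and $q$ are adjacent in $T$.
\item
\emph{Links} join $(A,u)$ to $(A+u,u)$ whenever $u$ is even. We say that this link lies \emph{over} $u$.
\end{itemize}
One may think of $p$ as the position of a lamplighter and of $A$ as the state of the lamps.
The degree of $(A,p)$ is $4$ if $p$ is even and $3$ if $p$ is odd.
Write $T_A$ for the copy of $T$ with first coordinate $A$.

We will prove that $\Gamma$ is geodetic.
Its other properties are easier, and we collect them first.

\begin{Prop}\label{Props}
The graph $\Gamma$ is $2$-connected and one-ended, and has every finite graph as a minor.
The group $G=X\rtimes F$ acts on $\Gamma$, freely on the vertices and with two orbits of vertices.
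\end{Prop}

\begin{proof}
If $A\neq B$, then $A+B$ is an even vertex, and $T_A$ is joined to $T_B$ by the link over $A+B$.
Contracting all the trees $T_A$ thus gives an infinite complete graph.
Hence $\Gamma$ is connected and has every finite graph as a minor.

Let $K$ be a finite set of vertices.
The trees that miss $K$ are pairwise joined, so they lie in one component $C$ of $\Gamma-K$.
If $T_A$ is one of the finitely many trees that meet $K$, then $T_A-K$ has finitely many components.
Each infinite one has links to infinitely many different trees, and so lies in $C$.
Thus $C$ contains all but finitely many vertices, and $\Gamma$ is one-ended.
If $K$ is a single vertex, then all components of $T_A-K$ are infinite, so $\Gamma-K$ is connected.

Finally, let $(B,g)\in G$ act by $(A,p)\mapsto(B+gA,gp)$.
This preserves tree edges, and it preserves links because $g$ is linear.
Since $F$ acts freely on the vertices of $T$ with two orbits, the same is true of the action of $G$ on $\Gamma$.
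\end{proof}

\begin{Thm}\label{Main}
The graph $\Gamma$ is geodetic.
\end{Thm}

\begin{proof}
Using the action of $X$, it suffices to consider shortest paths from $(0,p)$ to $(A,p')$.
Such a path is determined by the sequence $u_1,\ldots,u_k$ of vertices over which it uses links, since in the meantime it must follow segments in copies of $T$.
Call a finite sequence of even vertices with sum $A$ an \emph{itinerary}, and put $u_0=p$ and $u_{k+1}=p'$.
Every itinerary describes a walk from $(0,p)$ to $(A,p')$, whose length is the \emph{cost}
\[
k+\sum_{i=0}^{k}d(u_i,u_{i+1}).
\]
We must show that only one itinerary is \emph{optimal}, that is, of least cost.

If $A=0$, the empty itinerary has cost $d(p,p')$, and every other itinerary costs more.
So let $A\neq 0$.
There is then exactly one itinerary with fewer than two terms, namely the \emph{direct} itinerary $(A)$.
It suffices to prove the following: if $(u_1,\ldots,u_k)$ is optimal and $k\geq 2$, then the direct itinerary is not optimal, and no other itinerary with at least two terms is optimal.

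Fix such an itinerary.
We have $u_i\neq u_{i+1}$ for $1\leq i<k$, since otherwise we could delete both terms.
Let $m_i$ be the midpoint of $[u_i,u_{i+1}]$.
Reversing an optimal itinerary gives an optimal itinerary from $(0,p')$ to $(A,p)$, so each statement below has a mirror image.

\smallskip
\noindent\emph{Step 1. For $1\leq i<k$, the vertex $u_{i-1}$ lies in the branch at $m_i$ containing $u_i$, and $u_{i+2}$ lies in the branch at $m_i$ containing $u_{i+1}$.}

Let $w=u_i+u_{i+1}$.
By Lemma~\ref{Third}, we have $d(m_i,w)=d(m_i,u_i)$ and $d(w,u_{i+1})=d(u_i,u_{i+1})$.
Suppose that $u_{i-1}$ does not lie in the branch at $m_i$ containing $u_i$.
Then
\[
d(u_{i-1},w)\leq d(u_{i-1},m_i)+d(m_i,w)=d(u_{i-1},u_i).
\]
We also have
\[
d(w,u_{i+2})\leq d(u_i,u_{i+1})+d(u_{i+1},u_{i+2}).
\]
Replacing the two terms $u_i,u_{i+1}$ by the single term $w$ therefore lowers the cost, which is a contradiction.
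The second assertion is the mirror image of the first.

\smallskip
\noindent\emph{Step 2. For $1\leq i<k$, either $u_i\in[u_{i-1},u_{i+1}]$ or $u_{i-1}\in[u_i,u_{i+1}]$.}

Let $z$ be the median of $u_{i-1},u_i,u_{i+1}$, and suppose that $z$ differs from both $u_{i-1}$ and $u_i$.
Put
\[
j=d(z,u_i),\qquad \alpha=\min\{j,\,d(z,u_{i-1})\},
\]
so that $1\leq \alpha\leq j$.
By Step~1, $z$ lies on $[u_i,m_i]$ and is not $m_i$, so $d(z,u_{i+1})>j$.
Let $q$ be the vertex of $[z,u_{i-1}]$ at distance $\alpha$ from $z$, and let $q'$ be the vertex of $[z,u_{i+1}]$ at distance $j$ from $z$.
Extend $[q,q']$ beyond $q$ by $j-\alpha$ edges, in any way.
The resulting segment $P$ has length $2j$ and midpoint $z$, and its endpoints are even because $u_i$ is even.

By Lemma~\ref{Basis}, $u_i$ is a sum of distinct even vertices of $P$.
The summands within distance $j-\alpha$ of $q$ add up to an element $w\in X(q,j-\alpha)$.
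The other summands are among the last $\alpha$ even vertices of $P$, and they lie on $[q,q']\subseteq[u_{i-1},u_{i+1}]$.
Replace the term $u_i$ by $w$, omitted if $w=0$, followed by these other summands in their order from $q$ to $q'$.

The number of terms rises by at most $\alpha$.
The distance travelled in $T$ from $u_{i-1}$ to $u_{i+1}$ was $d(u_{i-1},u_{i+1})+2j$, and it is now at most $d(u_{i-1},u_{i+1})+2(j-\alpha)$.
The cost has fallen by at least $\alpha$, which is a contradiction.

\smallskip
\noindent\emph{Step 3. The shape of the itinerary.}

For $1<i<k$, the second alternative of Step~2 is impossible.
Indeed, by Step~1, $u_i$ and $u_{i+1}$ lie in the same branch at $m_{i-1}$, and this branch does not contain $u_{i-1}$.
Hence $u_1,\ldots,u_k$ are distinct and lie in this order on the segment $Q=[u_1,u_k]$.
Let $c$ be the midpoint of $Q$, and let $2r$ be its length.

Let $\bar p$ be the vertex of $Q$ nearest to $p$, and put $e=d(u_1,\bar p)$.
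Step~2 with $i=1$ gives two cases.
Either $u_1\in[p,u_2]$, so that $\bar p=u_1$ and $e=0$, or $p\in[u_1,u_2]$, so that $\bar p=p$.
In the second case, Step~1 places $p$ strictly before $m_1$.
Define $\bar p'$ and $e'=d(u_k,\bar p')$ in the same way at the other end.
In all cases we have
\begin{equation}\label{ends}
2e<d(u_1,u_2),\qquad 2e'<d(u_{k-1},u_k).
\end{equation}

In particular $e,e'<r$.
So $p$ lies in the branch at $c$ containing $u_1$, and $p'$ lies in the branch containing $u_k$.
By Lemma~\ref{Third}, $A$ lies in the third branch, at distance $r$ from $c$.
It follows that
\begin{itemize}
\item
$c$ is the median of $p$, $p'$ and $A$, and $r=d(c,A)$;
\item
$\bar p$ is the vertex of $[c,p]$ at distance $\min\{r,d(c,p)\}$ from $c$, and $e=r-d(c,\bar p)$;
\item
$\bar p'$ and $e'$ are obtained from $p'$ in the same way.
\end{itemize}
Thus $c,r,\bar p,\bar p',e,e'$ depend only on $p$, $p'$ and $A$.
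They are the same for every optimal itinerary with at least two terms.

\smallskip
\noindent\emph{Step 4. The direct itinerary is not optimal, and $e+e'<r$.}

By Step~3, the costs of $(u_1,\ldots,u_k)$ and of the direct itinerary are, respectively,
\[
d(p,p')+2e+2e'+k\qquad\text{and}\qquad d(p,p')+2r+1.
\]
The first is at most the second and $k\geq 2$, so $e+e'<r$.
If $k=2$, the two costs have different parities, so they are not equal.
If $k\geq 3$, we use that the distances $d(u_i,u_{i+1})$ for $1\leq i<k$ are even and positive.
Together with \eqref{ends}, this gives
\[
2r\geq(2e+2)+2(k-3)+(2e'+2)=2e+2e'+2(k-1).
\]
The direct itinerary then costs at least $k-1$ more than $(u_1,\ldots,u_k)$.

\smallskip
\noindent\emph{Step 5. Uniqueness.}

Let $Q_1$ be the initial subsegment of $Q$ of length $2e$, whose midpoint is $\bar p$.
Let $Q_2$ be the final subsegment of length $2e'$, whose midpoint is $\bar p'$.
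They are disjoint because $e+e'<r$.

Let $(v_1,\ldots,v_l)$ be any optimal itinerary with $l\geq 2$, and apply Step~3 to it.
We obtain $d(v_1,\bar p)=e$ and $d(v_l,\bar p')=e'$.
By Lemma~\ref{Basis}, $v_1$ is a sum of even vertices of $Q_1$, and $v_l$ is a sum of even vertices of $Q_2$.
By \eqref{ends}, applied to this itinerary, the distinct vertices $v_2,\ldots,v_{l-1}$ lie in order on $[\bar p,\bar p']$, at distance more than $e$ from $\bar p$ and more than $e'$ from $\bar p'$.
They therefore lie on $Q$, outside $Q_1\cup Q_2$.
The same holds for $u_2,\ldots,u_{k-1}$.

The even vertices of $Q$ are linearly independent.
We may thus compare separately the contributions of $Q_1$, of $Q_2$, and of the rest of $Q$ to the equation
\[
u_1+\cdots+u_k=v_1+\cdots+v_l .
\]
This gives $v_1=u_1$, $v_l=u_k$ and $\{v_2,\ldots,v_{l-1}\}=\{u_2,\ldots,u_{k-1}\}$.
Both itineraries list the middle terms in their order from $\bar p$ to $\bar p'$, so the itineraries are equal.
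\end{proof}

Together with Proposition~\ref{Props}, this has the following consequence for graphs.

\begin{Corollary}\label{graph}
There is a $2$-connected, one-ended, quasi-transitive geodetic graph in which every vertex has degree $3$ or $4$.
In particular, a locally finite, quasi-transitive geodetic graph need not be quasi-isometric to a tree.
\end{Corollary}

The answer to Shapiro's question now follows.

\begin{Thm}\label{result}
The group $H=(X\rtimes F)*\Z$ has a $7$-regular geodetic Cayley graph that has every finite graph as a minor.
It contains an infinite elementary abelian $2$-group, and it is neither virtually free nor finitely presented.
\end{Thm}

\begin{proof}
By Proposition~\ref{Props} and Theorem~\ref{Main}, we may apply Lemma~\ref{Glue} to the action of $G=X\rtimes F$ on $\Gamma$.
This gives a geodetic Cayley graph of $H$ of degree $4+3$.
It contains $\Gamma$, and so has every finite graph as a minor.
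The subgroup $X$ is an infinite elementary abelian $2$-group, so $H$ has no torsion-free subgroup of finite index and is not virtually free.

It remains to show that $H$ is not finitely presented.
As $G$ is obtained from $H$ by killing one generator, it is enough to prove this for $G$.
Let $a,b$ be a basis of $F$, and fix an even vertex $o$.
Take a further letter $s$, and for an even vertex $u=go$ write $s_u=gsg^{-1}$.
Then
\begin{equation}\label{pres}
G=\langle a,b,s \mid s^2=1,\ s_us_v=s_{u+v}\ \text{for distinct even } u,v\rangle ,
\end{equation}
with $s$ corresponding to $o\in X$.
Indeed, these relations hold in $G$.
In the group they present, the normal closure of $s$ consists of the identity and the elements $s_u$, so it maps isomorphically onto $X$, and the quotient by it is $F$.

If $G$ were finitely presented, then finitely many of the relations in \eqref{pres} would imply all the others.
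Choose $n\geq 1$ such that these involve only pairs with $d(u,v)\leq 2n$.
By Remark~\ref{choice}, the construction yields a second addition that agrees with the first on all such pairs, but not on some pair at distance $2n+2$.
The semidirect product formed with the second addition satisfies the finitely many chosen relations, and violates another relation in \eqref{pres}.
This is a contradiction.
\end{proof}

There are only countably many plain groups.
The freedom in Proposition~\ref{Space} shows that the class of geodetic groups is much larger.

\begin{Corollary}\label{many}
There are $2^{\aleph_0}$ pairwise non-isomorphic geodetic groups.
In particular, there are geodetic groups with unsolvable word problem.
\end{Corollary}

\begin{proof}
By Remark~\ref{choice}, the construction yields $2^{\aleph_0}$ additions on $X$.
The addition can be read off from the relations \eqref{pres}, which hold between the generators $a,b,s,z$ of $H=G*\langle z\rangle$.
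So different additions give different quotients of the free group on these four letters.
A countable group has only countably many generating $4$-tuples, so $2^{\aleph_0}$ isomorphism types occur.
Up to isomorphism, only countably many finitely generated groups have solvable word problem.
\end{proof}

\begin{Remark}\label{gap}
The argument of \cite{EGPST} depends on its Theorem~4.8, which states that a topology on geodesic rays is independent of the base point.
The first case of that proof takes the following as immediate.
If $\xi$ is a geodesic ray starting with an edge $xy$, then a geodesic ray from $y$ that follows $\xi$ for long enough remains geodesic when $xy$ is prefixed to it.

This fails in $\Gamma$.
Let $\xi$ be a geodesic ray in $T_0$ starting with $x=(0,q)$ and $y=(0,p)$, where $p$ is even, and let $r\geq 2$ be even.
Let $(0,v)$ be the vertex of $\xi$ at distance $r$ beyond $y$.
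Let $u$ be a vertex at distance $r$ from $p$ in the branch at $p$ containing $q$.
Then $w=u+v$ lies at distance $r$ from $p$ in the third branch.

For any $p'$ in that third branch, the median of $p$, $p'$ and $v$ is $p$.
By Step~3, no itinerary from $y$ to $(v,p')$ with at least two terms is optimal, so the direct one is.
Hence there is a geodesic ray from $y$ that follows $\xi$ for $r$ edges, crosses the link over $v$, and continues through $(v,p)$ and $(v,w)$.
It reaches $(v,w)$ after $3r+1$ edges, and prefixing $xy$ gives a path of length $3r+2$.
However, the itinerary $(u,w)$ leads from $x$ to $(v,w)$ at cost $(r-1)+2r+2=3r+1$.
\end{Remark}

Our groups have torsion, are not finitely presented, and have infinitely many ends, although their free factor $X\rtimes F$ is one-ended.
We do not know whether a geodetic group that is not plain can be torsion-free, finitely presented, or one-ended.

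\end{document}
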